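\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
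\title[Brauer-Severi bundles and logarithmic forms]{Stable rationality of Brauer-Severi bundles and zeros of logarithmic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
\label{sec.intro}

This paper concerns the stable rationality of fibrations whose generic fiber is a form of projective space.
Over a rational surface, the Brauer class of such a fibration is encoded by a discriminant curve with a cyclic cover.
Artin and Mumford \cite{AM} obtained an obstruction to stable rationality from the Brauer group of the total space.
It vanishes when the discriminant is irreducible.

Irreducible discriminants came within reach with the specialization method of Voisin \cite{voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}.
It was applied to conic bundles in \cite{HKT}.
For forms of $\PP^2$, Kresch and Tschinkel \cite{KTmodels} constructed the necessary families of models.
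They proved the failure of stable rationality over $\PP^2$ when the discriminant is a very general curve of degree at least $6$ \cite{KTstable}; see \cite{xu} for bundles over threefolds.

These theorems do not decide the question for a given bundle, and special members can behave differently.
There are stably rational conic bundles which are not rational \cite{BCSS}.
There are stably rational smooth cubic threefolds \cite{TZ}, although a very general one is not stably rational \cite{EGS}.
Explicit stably irrational varieties can be produced by lifting a suitable variety from characteristic $p$, after an analysis of its singularities; see \cite{totaro}, which builds on \cite{kollar}, and \cite{ABBB}, \cite{AA} for conic bundles.

We introduce an obstruction which is read off from the given Brauer class, by computing the zeros of a $2$-form on the base.
It requires no model of the bundle, and it can be nontrivial when the discriminant has good reduction.
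We work over $\C$.
A variety is \emph{retract rational} if its identity map factors rationally through an affine space; stably rational varieties have this property.

\begin{defi}
\label{defn.bundle}
Let $S$ be a smooth projective variety and $\alpha\in\Br(\C(S))$.
A \emph{Brauer-Severi bundle of class $\alpha$} is a smooth projective variety with a morphism to $S$ whose generic fiber is a Brauer-Severi variety of class $\alpha$.
Its stable birational type depends only on $\alpha$.
For
\[ \xi=\sum_i\{f_i,g_i\}\in K_2(\C(S)) \]
we let $X_n(\xi)$ denote a Brauer-Severi bundle whose class is the sum $\xi_n=\sum_i(f_i,g_i)_n$ of symbol algebras of degree $n$, and we put
\[ \dlog\xi=\sum_i\frac{df_i}{f_i}\wedge\frac{dg_i}{g_i}. \]
\end{defi}

By the Merkurjev-Suslin theorem, every Brauer class has the form $\xi_n$.

\begin{theo}
\label{thm.symbols}
Let $S$ be a surface and $\xi\in K_2(\C(S))$.
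Suppose that $\dlog\xi$ is nonzero and vanishes along an irreducible curve $Z$ of positive geometric genus.
\begin{itemize}
\item[(i)] There exists $p_0$ such that $X_n(\xi)$ is not retract rational whenever $n$ has a prime factor greater than $p_0$.
\item[(ii)] Suppose that for every prime $p$ there is a $p$-adic place at which $Z$ is not a Mumford curve; this holds, e.g., if the Jacobian of $Z$ has complex multiplication.
Then $X_n(\xi)$ is retract rational for at most finitely many $n$.
\end{itemize}
\end{theo}

Places and Mumford curves are discussed in \S\ref{ss.places}.
For an example, let $f(x,y)=0$ be \emph{any} smooth projective plane curve of degree at least $4$, written in general affine coordinates.
The form $\dlog\{x,f\}$ vanishes along the smooth polar curve $\partial f/\partial y=0$.
So the Brauer-Severi bundle of $(x,f)_p$ is not stably rational, for all large primes $p$.

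The next result treats smooth discriminants.
Let $C\subset\PP^2$ be a smooth curve.
Every $\eta\in H^1(C,\Z/p\Z)$ is the residue of a unique class $\alpha_\eta\in\Br(\PP^2\smallsetminus C)[p]$, by \cite{AM}.
Let $X_\eta$ be a Brauer-Severi bundle of this class.
Its Brauer group is trivial.

\begin{theo}
\label{thm.smooth}
Let $p$ be an odd prime, and let $C\subset\PP^2$ be a curve of degree $d\ge6$ whose reduction $\overline C$ at some $p$-adic place is a smooth plane curve.
\begin{itemize}
\item[(i)] If $\overline C$ is ordinary, then the proportion of $\eta\in H^1(C,\Z/p\Z)$ for which $X_\eta$ is retract rational is at most $3(d-4)^2/p$.
\item[(ii)] There is a dense open subscheme $U$ of the space of plane curves of degree $d$ over $\F_p$, such that if $\overline C$ lies in $U$ then some $X_\eta$ is not retract rational.
\end{itemize}
\end{theo}

Part (i) applies to the Fermat curve of degree $d$, for all $p\equiv1\pmod d$.
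Part (ii) gives examples over number fields for every odd $p$ and every $d\ge6$.
In the setting of \cite{KTmodels}, \cite{KTstable} there is a short equation.

\begin{theo}
\label{thm.explicit}
The fourfold
\[ u^3+xv^3+x^2w^3-3xuvw=(x^2+y^2)^3+x(y^4+y^2+1)-x^3y \]
is birational to a Brauer-Severi surface bundle over $\PP^2$ with smooth sextic discriminant, and is not retract rational over $\C$.
\end{theo}

The obstruction extends to bases of any even dimension.

\begin{theo}
\label{thm.higher}
Let $\dim(S)=2r$ and $\xi\in K_2(\C(S))$.
Let $Z\subset S$ be a prime divisor along which $\omega=\dlog\xi$ is generically regular, and suppose that $\omega^r$ is nonzero and vanishes along $Z$.
Assume that these data are defined over a number field.
Then for every sufficiently large prime $p$ the following holds.
If the reduction of $Z$ at some prime above $p$ is not geometrically uniruled, then $X_n(\xi)$ is not retract rational for any $n$ divisible by $p$.
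\end{theo}

We sketch the argument for a surface.
On $X=X_p(\xi)$ the class $\xi$ becomes divisible by $p$, and so does $\dlog\xi$.
Near a simple zero we have $\dlog\xi=x\,dx\wedge dz$, up to a unit.
Hence $dx\wedge dz$ is divisible by $p$ at the boundary of the $p$-adic tube $|x|<1$ around $Z$.
A rational curve can leave a residue class in this tube only through that boundary, since $Z$ is not rational.
If $X$ is retract rational, then Cauchy's formula on rational curves carries the divisibility into the interior.
But $\xi_p$ already splits on a region where $|x|$ is about $|p|^{1/2}$, and there $dx\wedge dz$ is too large.

The use of differential forms in characteristic $p$ against rationality is due to Koll\'ar \cite{kollar} and Totaro \cite{totaro}.
The form attached to a cohomology class mod $p$ is the symbol of Bloch and Kato \cite{BK}, which was applied to algebraic cycles by Bloch and Esnault \cite{BE}.
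The relation between this form and the behavior of a Brauer class on $p$-adic discs is the subject of \cite{BN}; our Sections \ref{sec.local1} and \ref{sec.local2} are in that spirit.
The new ingredient is the maximum principle of Section \ref{sec.max}.

\begin{rema}
\label{rem.shokurov}
Let $S$ be a rational surface, and let $Z\in|K_S+D|$ be the zero divisor of a $2$-form with logarithmic poles along $D$.
Then $h^0(Z,\omega_Z)=h^0(S,2K_S+D)$.
So our hypothesis forces $|2K_S+D|\ne\emptyset$.
This is the condition in Shokurov's conjecture on the irrationality of conic bundles, proved in \cite{CKPZ}.
\end{rema}

\begin{rema}
\label{rem.limits}
Exceptional values of $n$ do occur in Theorem \ref{thm.symbols}.
Let $P=y^3+a(x)y+b(x)$ be irreducible with nonsquare discriminant $\Delta(x)$, where $a$ is separable of degree at least $3$.
Then $\dlog\{\Delta,P\}$ vanishes along $3y^2+a(x)=0$, whereas $X_2(\{\Delta,P\})$ is stably rational \cite{BCSS}.
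Our method gives no information for $n=2$, or when all components of the zero curve are rational.
We also do not know whether the varieties in the theorems above admit a decomposition of the diagonal.
\end{rema}

\section{Preliminaries}
\label{sec.prelim}

\subsection{Symbols}
\label{ss.symbols}
We refer to \cite{GS} for Milnor $K$-theory, which we write additively.
For a field $L$ containing $\C$, the map $\xi\mapsto\xi_n$ is an isomorphism $K_2(L)/n\to\Br(L)[n]$, by \cite{MS}.
In particular,
\begin{equation}
\label{eqn.MS}
\xi\in nK_2(\C(X_n(\xi))).
\end{equation}
Symbols with an entry in $\C^*$ contribute neither to $\xi_n$ nor to $\dlog\xi$.
We discard them whenever convenient.

\begin{lemm}
\label{lem.unitsdivisor}
Let $Z\subset S$ be a prime divisor along which $\dlog\xi$ is generically regular.
Then, up to symbols with an entry in $\C^*$, the class $\xi$ is a sum of symbols of units of $\cO_{S,Z}$.
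\end{lemm}

\begin{proof}
Let $x$ be a uniformizer.
Then $\xi$ is a sum of symbols of units and of one symbol $\{w,x\}$, with $w$ a unit.
The residue of $\dlog\xi$ is $\pm\dlog(w|_Z)$, so $w|_Z$ is constant.
We may therefore suppose that $w=1-xa$ with $a\in\cO_{S,Z}$.
If $a$ is a unit, then $\{w,x\}=-\{w,a\}$.
Otherwise $w=(1-x)(1-xa')$ with $a'=(a-1)/(1-x)$ a unit, and $\{w,x\}=-\{1-xa',a'\}$.
\end{proof}

\subsection{Places and models}
\label{ss.places}
A \emph{$p$-adic place} is a valuation $v\colon\C^*\to\Q$ with $v(p)=1$ which is discrete on every finitely generated subfield.
We denote its valuation ring by $\fo$ and its residue field, which is algebraically closed, by $k$.
We set
\[ \delta=\frac1{p-1}. \]
A discrete valuation of residue characteristic $p$ on a finitely generated subfield of $\C$ extends to a $p$-adic place with $k$ uncountable.
Indeed, we may take the Gauss extension for a transcendence basis and extend it to the algebraic closure.

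A \emph{model} of a variety $S$ is an integral flat projective $\fo$-scheme $\cS$ with function field $\C(S)$.
A curve is \emph{not a Mumford curve} at $v$ if the special fiber of some model has a generically smooth component of positive geometric genus.
By the semistable reduction theorem, this holds when the genus is positive and the Jacobian has good reduction at $v$.

\subsection{Polydiscs}
\label{ss.polydiscs}
Let $m=\dim(S)$, and let $s\in\cS(k)$ be a point at which $\cS$ is smooth over $\fo$.
By \emph{coordinates} at $s$ we mean $y_1,\dots,y_m\in\cO_{\cS,s}$ that vanish at $s$ and define a map to $\A^m_\fo$ which is \'etale at $s$.

Let $w=(w_1,\dots,w_m)$ be positive rational numbers.
Choose $c_i\in\fo$ with $v(c_i)=w_i$, and put
\[ Y_i=y_i/c_i. \]
We give $\C(Y_1,\dots,Y_m)$ the Gauss valuation and let $H_w$ be its Henselization.
The valuation is still denoted by $v$.
The valuation ring of $H_w$ dominates the local ring of $\A^m_\fo$ at the image of $s$.
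Hence it contains the Henselization $\cO^h_{\cS,s}$, and
\[ \C(S)\subset H_w. \]
This defines a tautological $H_w$-point of $S$, which we regard as the generic point of the polydisc $v(y_i)\ge w_i$.

\begin{lemm}
\label{lem.small}
Let $a,b\in H_w$ have positive valuation.
\begin{itemize}
\item[(i)] If $v(a)>v(n)+\delta$, then $1+a$ is an $n$th power.
\item[(ii)] If $v(ab)>v(n)+\delta$, then $(1-a,1-b)_n=0$.
\end{itemize}
\end{lemm}

\begin{proof}
By Hensel's lemma, $1+a$ has roots of every order prime to $p$.
If $v(a)>1+\delta$, then it has a $p$th root $1+a'$ with $v(a')=v(a)-1$.
This gives (i).
For (ii) we may assume $ab\ne0$.
Put $q=-a(1-b)/(1-a)$, so that $1-q=(1-ab)/(1-a)$.
The Steinberg relation gives
\[ \{1-ab,q\}=\{1-a,q\}=\{1-a,1-b\}, \]
and we apply (i) to $1-ab$.
\end{proof}

\subsection{The form of a Brauer class}
\label{ss.form}
Let $\cS$ be a smooth model, of relative dimension $2$, with generic fiber $S$.
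Every $a\in\C(S)^*$ is a constant times a unit at the generic point of $\cS_k$.
Reduction of that unit defines a homomorphism
\[ \C(S)^*\to k(\cS_k)^*/k^*,\qquad a\mapsto\bar a. \]
We have $\dlog\bar a\wedge\dlog\overline{(1-a)}=0$.
This is clear if $a$ and $1-a$ are units.
Otherwise one of the two reductions is trivial, or they are equal.
So there is a homomorphism
\[ \Br(\C(S))[p]=K_2(\C(S))/p\to\Omega^2_{k(\cS_k)/k},\qquad\alpha\mapsto\omega_\alpha, \]
sending $(a,b)_p$ to $\dlog\bar a\wedge\dlog\bar b$; cf.\ \cite{BK}.

\begin{lemm}
\label{lem.unitsmodel}
Let $\zeta$ be the generic point of a curve in $\cS_k$ which does not lie in the closure of the ramification divisor of $\alpha$.
Then $\alpha=\sum(a_i,b_i)_p$ with $a_i,b_i\in\cO_{\cS,\zeta}^*$.
In particular, $\omega_\alpha$ is regular at $\zeta$.
\end{lemm}

\begin{proof}
Write $\alpha=\xi_p$.
The tame symbol of $\xi$ is nontrivial along finitely many curves of $S$.
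It is a $p$th power along those whose closure contains $\zeta$.
We descend all these data to a finitely generated field $K$, with uniformizer $\pi$.
Let $\Lambda$ be the local ring of the descended model at the image of $\zeta$.
It has dimension $2$ and is essentially smooth over a discrete valuation ring.
So the Gersten complex
\[ K_2(\Lambda)\to K_2(\Frac\Lambda)\to\bigoplus_{\mathrm{ht}(\mathfrak p)=1}\kappa(\mathfrak p)^*\to\Z \]
is exact \cite{bloch}.

Since $\Lambda/\pi$ is a discrete valuation ring, the summand for $\mathfrak p=(\pi)$ maps onto $\Z$.
Hence tame symbols at the other primes may be prescribed freely.
After changing $\xi$ by a multiple of $p$, we may suppose that its only nontrivial tame symbol is at $(\pi)$.
This one then has order $0$, so it lifts to some $u\in\Lambda^*$.
Now $\xi\pm\{\pi,u\}$ comes from $K_2(\Lambda)$, which is generated by symbols of units \cite{SD}.
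Finally, $\pi\in\C^*$.
\end{proof}

\section{A maximum principle}
\label{sec.max}

In this section we prove the obstruction.
It applies to any variety on which a class in the top Milnor $K$-group of the base becomes divisible.
We fix a $p$-adic place and use the notation of \S\ref{ss.polydiscs}.

\begin{theo}
\label{thm.max}
Let $\beta\in K^M_m(\C(S))$, and suppose that
\[ \dlog\beta=c\,h\,dy_1\wedge\dots\wedge dy_m, \]
where $c\in\C^*$ and $h\in\cO_{\cS,s}$ is nonconstant and vanishes at $s$.
Let $X\to S$ be a dominant morphism of varieties and $e$ a positive integer.
Assume:
\begin{itemize}
\item[(a)] $h$ does not vanish identically on any rational curve in $\cS_k$ through $s$;
\item[(b)] $\beta$ is divisible by $p^e$ in $K^M_m(\C(X))$;
\item[(c)] the fiber of $X\to S$ over the tautological $H_w$-point has a Zariski dense set of $H_w$-points;
\item[(d)] $\varepsilon:=e-v(c)-\sum_iw_i$ is positive.
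\end{itemize}
Then $X$ is not retract rational.
Moreover, the degree of every dominant generically finite map $\A^N\dra X$ is divisible by $p^{\lceil\varepsilon\rceil}$.
\end{theo}

\begin{proof}
Let $u\colon\A^N\dra X$ be dominant.
We suppose either that $u$ is generically finite of degree $D$, or that $u$ has a rational section, in which case we put $D=1$.
We have to show that $v(D)\ge\varepsilon$.
Let $g\colon\A^N\dra S$ be the composite map.

\medskip

{\em Step 1. A line.}
Write $\beta=p^e\beta'$ over $\C(X)$, with $\beta'$ a sum of symbols.
Choose a dense open $X^\circ\subset X$ on which $h$ and the $y_i$ are regular and the entries of these symbols are units.
On $X^\circ$ we have
\begin{equation}
\label{eqn.divisible}
c\,h\,dy_1\wedge\dots\wedge dy_m=p^e\dlog\beta'.
\end{equation}
Let $W\subset\A^N$ be the open set on which $u$ is defined and maps to $X^\circ$.

By (c), we may choose a general $H_w$-point of $X$ above the tautological point.
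If $u$ has a section, this point lifts to $W$.
Otherwise its pre-image in $W$ is finite \'etale of degree $D$.
In both cases it lifts to a point $P\in W(H')$, for a finite extension $H'$ of $H_w$ with $v([H':H_w])\le v(D)$.
Since $h\circ g$ is nonconstant, there is also a point $P_0\in W(\C)$ with $h(g(P_0))\in\fo^*$.

We descend all these data to a finitely generated field $K\subset\C$, with valuation ring $\fo_K$ and uniformizer $\pi$.
The field $H_w$ is replaced by the Henselization $F$ of $K(Y_1,\dots,Y_m)$, and $H'$ by an extension $F'$ of $F$ with
\begin{equation}
\label{eqn.degree}
v([F':F])\le v(D).
\end{equation}
The valuation ring $\fo_F$ is an excellent Henselian discrete valuation ring with uniformizer $\pi$.
We keep the notation $\cS$ for the model over $\fo_K$.
From now on, differentials are taken over $K$.

Composing the line $t\mapsto(P+tP_0)/(1+t)$ with $g$, we obtain a morphism of $\fo_K$-schemes
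\[ \varphi\colon\PP^1_{F'}\to\cS, \]
for which $\varphi(0)$ is the tautological point.
Put $T=\varphi^*h\in F'(t)$.
Its value at $t=0$ is $h$, viewed as an element of $F$; we call this element $h_0$.
We have $v(h_0)>0$, whereas $T(\infty)$ is a unit.
So $F'(t)$ is finite over $F(T)$.

Let $\cP$ be the normalization in $F'(t)$ of the projective $T$-line over $\fo_F$.
Its generic fiber is $\PP^1_{F'}$.
Since $F$ is Henselian, each closed point of the generic fiber specializes to a single point of the special fiber.
Let $b$ be the specialization of $t=0$.
The function $T$ vanishes at $b$, so $t=\infty$ does not specialize to $b$.

\medskip

{\em Step 2. The functions $\varphi^*y_i$ are regular at $b$.}
Let $\cP'$ be the normalization of the closure of the graph of $\varphi$ in $\cP\times_{\fo_K}\cS$.
The fiber $E$ of $\cP'\to\cP$ over $b$ is connected, by Zariski's main theorem.
It contains a point that maps to $s$, namely the specialization of $t=0$.

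Let $\Gamma$ be a one-dimensional component of $E$ whose image in $\cS$ contains $s$.
By the ruled residue theorem \cite{ohm}, the normalization of $\Gamma$ is $\PP^1_\kappa$, for a finite extension $\kappa$ of the residue field of $F$.
Since $T$ vanishes on $\Gamma$, the function $h$ vanishes on the image of $\PP^1_\kappa\to\cS_\kappa$.
Condition (a) is insensitive to extension of the algebraically closed ground field.
So this image is the point $s$.

By connectedness, all of $E$ maps to $s$.
Thus $\varphi^*y_i$ is regular in a neighborhood of $E$.
As $\cP'\to\cP$ is proper and birational and $\cP$ is normal, $\varphi^*y_i$ is regular at $b$.

\medskip

{\em Step 3. A trace.}
Put $dY=dY_1\wedge\dots\wedge dY_m$, and define $\psi\in F'(t)$ by
\[ \varphi^*(dy_1\wedge\dots\wedge dy_m)\wedge dt=\psi\,dY\wedge dt. \]
So $\psi=\det(\partial_i\varphi^*y_j)$, where $\partial_i$ is the extension of $\partial/\partial Y_i$ to $F'(t)$ with $\partial_it=0$.
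By Step 2, $\psi$ is regular at every closed point of $\PP^1_{F'}$ that specializes to $b$.
Since $(\varphi^*y_j)(0)=c_jY_j$, we have
\[ \psi(0)=c_1\cdots c_m. \]

Let $\Lambda$ be the Henselization of $\fo_F[T]$ at $(\pi,T)$, a regular local ring of dimension $2$.
The Henselization of $\cO_{\cP,b}$ is a normal domain, finite over $\Lambda$.
Let $L$ be its field of fractions.
We define $\Theta\in\Frac\Lambda$ as the coefficient of a trace of $1$-forms relative to $F$:
\[ \Tr_{L/\Frac\Lambda}\Big(\psi\,\frac{dt}t\Big)=\Theta\,dT. \]
A height one prime of $\Lambda$ other than $(\pi)$ corresponds to a closed point of the $T$-line over $F$.
After completion at such a prime, the trace becomes the sum of the local traces over those points of $\PP^1_{F'}$ which lie above it and specialize to $b$.
The local trace of a regular form is regular.
The local trace of a form with a simple pole has at most a simple pole, and residues commute with trace.
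Among the points specializing to $b$, the only pole of $\psi\,dt/t$ is $t=0$.
Therefore
\begin{equation}
\label{eqn.residue}
(T-h_0)\Theta\in\Lambda[1/\pi],\qquad
\big((T-h_0)\Theta\big)\big|_{T=h_0}=[F':F]\,c_1\cdots c_m.
\end{equation}

\medskip

{\em Step 4. The bound at the boundary.}
We pull back \eqref{eqn.divisible} to $F'(t)$, multiply by $\dlog t$, and take the trace.
The norm in Milnor $K$-theory corresponds under $\dlog$ to the trace of forms, as one sees by passing to a Galois closure.
Hence
\[ c\,T\,\Theta\,dY\wedge dT=p^e\dlog\gamma,\qquad\gamma=N_{L/\Frac\Lambda}\{\beta',t\}. \]
Every nonzero element of $\Frac\Lambda$ is a power of $\pi$ times a unit of $\Lambda_{(\pi)}$, and $d\pi=0$.
The derivations $\partial/\partial Y_i$ and $\partial/\partial T$ preserve $\Lambda_{(\pi)}$, because $\Lambda$ is ind-\'etale over $\fo_K[Y_1,\dots,Y_m,T]$.
So $\dlog\gamma\in\Lambda_{(\pi)}\,dY\wedge dT$.
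As $T$ is a unit of $\Lambda_{(\pi)}$, we obtain
\[ (T-h_0)\Theta\in\Lambda[1/\pi]\cap c^{-1}p^e\Lambda_{(\pi)}=c^{-1}p^e\Lambda. \]
We have $\Lambda/(T-h_0)=\fo_F$.
Now \eqref{eqn.residue} gives
\[ v([F':F])+\sum_iw_i\ge e-v(c), \]
and with \eqref{eqn.degree} we conclude that $v(D)\ge\varepsilon$.
\end{proof}

\section{Local analysis I}
\label{sec.local1}

To apply Theorem \ref{thm.max} we need a large polydisc on which the Brauer class splits.
We begin with surfaces.

\begin{prop}
\label{prop.tube}
Let $\dim(S)=2$, and let $x$, $z$ be coordinates at $s$.
Let $\xi$ be a sum of symbols of units of $\cO_{\cS,s}$, such that $\dlog\xi$ is divisible by $x$.
If
\[ w_1>\frac{v(n)+\delta}2\qquad\text{and}\qquad w_2>0, \]
then $\xi_n$ vanishes in $\Br(H_w)$.
\end{prop}

\begin{proof}
Let $R=\cO^h_{\cS,s}$, and let $A\subset R$ be the Henselization of $\fo[z]$ at the image of $s$.
Then $R=A\oplus xR$.
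Every unit of $R$ can be written as
\[ u=u_0(1+xu_1)(1+x^2u_2),\qquad u_0\in A^*,\quad u_1\in A,\quad u_2\in R. \]
We expand $\xi_n$ accordingly in $\Br(H_w)$.
The factors $1+x^2u_2$ and the symbols $(1+xu_1,1+xu_1')_n$ do not contribute, by Lemma \ref{lem.small}.
The symbols $(u_0,u_0')_n$ vanish by Tsen's theorem, since $\Frac A$ is algebraic over $\C(z)$.
What remains has the form
\[ \xi_n=\sum_j(1+xa_j,b_j)_n,\qquad a_j\in A,\quad b_j\in A^*. \]
The same expansion gives $\dlog\xi\equiv dx\wedge\sum_ja_j\dlog b_j\pmod x$.
So the hypothesis says that
\begin{equation}
\label{eqn.oneform}
\sum_ja_j\dlog b_j=0\quad\text{in }\Omega^1_{A/\fo}.
\end{equation}

By Lemma \ref{lem.small}(i), the class of $1+xa$ modulo $n$th powers is additive in $a$.
Thus there is a homomorphism
\[ \lambda\colon A\otimes_\Z A^*\to\Br(H_w),\qquad a\otimes b\mapsto(1+xa,b)_n. \]
The ring $A$ is additively generated by its units.
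By \cite[Lem.\ 4.2]{BK}, the kernel of the surjection $A\otimes A^*\to\Omega^1_{A/\Z}$, $a\otimes b\mapsto a\dlog b$, is generated by the elements
\[ \sum_ia_i\otimes a_i-\sum_ja'_j\otimes a'_j,\qquad a_i,a'_j\in A^*,\quad\sum_ia_i=\sum_ja'_j. \]
For a unit $a$, the Steinberg relation gives $\lambda(a\otimes a)=-(1+xa,-x)_n$, which is additive in $a$.
So $\lambda$ factors through $\Omega^1_{A/\Z}$.
It vanishes on $A\otimes\fo^*$, hence factors through $\Omega^1_{A/\fo}$.
We conclude by \eqref{eqn.oneform}.
\end{proof}

This yields a criterion for an individual Brauer class.

\begin{theo}
\label{thm.criterion}
Let $p$ be an odd prime, $S$ a surface with a smooth model $\cS$ at a $p$-adic place, and $\alpha\in\Br(\C(S))[p]$.
Suppose that $\omega_\alpha$ has a simple zero along an irreducible curve $Z\subset\cS_k$ of positive geometric genus, which does not lie in the closure of the ramification divisor of $\alpha$.
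Then a Brauer-Severi bundle of class $\alpha$ is not retract rational, and has no unirational parametrization of degree prime to $p$.
\end{theo}

\begin{proof}
Let $\zeta$ be the generic point of $Z$.
By Lemma \ref{lem.unitsmodel} we have $\alpha=\xi_p$, where $\xi$ is a sum of symbols of units at $\zeta$.
Write $\dlog\xi$ as $x$ times a local generator of $\Omega^2_{\cS/\fo}$.
Since $\dlog\xi$ reduces to $\omega_\alpha$, the function $x$ reduces to a local equation of $Z$.
At a general point $s\in Z(k)$ we may complete $x$ to coordinates $x$, $z$.
Then $\dlog\xi=h\,dx\wedge dz$, where $h$ is $x$ times a unit.

As $p$ is odd, we have $\delta<1$.
Choose $w_1>(1+\delta)/2$ and $w_2>0$ with $w_1+w_2<1$.
We apply Theorem \ref{thm.max} with $\beta=\xi$ and $c=e=1$.
Condition (a) holds because $Z$ is not rational, (b) is \eqref{eqn.MS}, and (d) holds by the choice of $w$.
By Proposition \ref{prop.tube}, the fiber over $H_w$ is a projective space, which gives (c).
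\end{proof}

\section{Local analysis II}
\label{sec.local2}

In higher dimension we use a point at which $\dlog\xi$ is degenerate.
The polydisc can be enlarged in the directions of the kernel.

\begin{prop}
\label{prop.degenerate}
Let $\dim(S)=2r$, and let $\xi$ be a sum of symbols of units of $\cO_{\cS,s}$.
Suppose that $(\dlog\xi)^r$ vanishes at a section $\sigma\in\cS(\fo)$ through $s$.
Then there are coordinates at $s$ such that $\xi_n$ vanishes in $\Br(H_w)$ for
\[ w=\Big(\frac\mu3,\frac\mu3,\frac\mu2,\dots,\frac\mu2\Big), \]
for every rational $\mu>v(n)+\delta$.
\end{prop}

\begin{proof}
Choose coordinates vanishing along $\sigma$.
Let $I$ be the ideal and $M$ the free $\fo$-module that they generate.
The value of $\dlog\xi$ at $\sigma$ is a degenerate element $\theta\in\bigwedge^2M$.
So it lies in $\bigwedge^2M'$, for a direct summand $M'\subset M$ of rank $2r-2$.
After a linear change of coordinates, $y_3,\dots,y_{2r}$ is a basis of $M'$.

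Every unit of $\cO_{\cS,s}$ is a product $u_0(1+\ell)(1+q)$ with $u_0\in\fo^*$, $\ell\in M$, and $q\in I^2$.
Elements of $I$ have valuation at least $\mu/3$ in $H_w$.
So $(1+I^2,1+I)_n=0$, by Lemma \ref{lem.small}(ii).
It follows that
\[ B(\ell,\ell')=(1+\ell,1+\ell')_n \]
is biadditive on $M$, and that
\[ \xi_n=\sum_jB(\ell_j,\ell'_j),\qquad\text{where}\quad\theta=\sum_j\ell_j\wedge\ell'_j. \]
For $a\in\fo$ we have $B(a\ell,\ell)=0$, by Tsen's theorem for $\C(\ell)$.
Applying this to $\ell+\ell'$, we find
\[ B(a\ell,\ell')=-B(a\ell',\ell)=B(\ell,a\ell'). \]
So $B$ factors through $\bigwedge^2M$.
It vanishes on $\bigwedge^2M'$ by Lemma \ref{lem.small}(ii), since elements of $M'$ have valuation at least $\mu/2$.
\end{proof}

\section{Smooth discriminants}
\label{sec.smooth}

Here we prove Theorems \ref{thm.smooth} and \ref{thm.explicit}.
We take $\cS=\PP^2_\fo$.
Let $C$ have degree $d$ and smooth reduction $\overline C$, defined by a form $G$ over $k$.
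The $2$-forms on $\PP^2_k$ with at most a simple pole along $\overline C$ are the forms
\[ P\,\Omega/G,\qquad\deg(P)=d-3, \]
where $\Omega$ generates $\Omega^2_{\PP^2}(3)$.
The residue map identifies them with $H^0(\overline C,\Omega^1)$, compatibly with the Cartier operator.
Let $V$ be the $\F_p$-vector space of those $P$ for which $P\,\Omega/G$ is fixed by the Cartier operator.

\begin{prop}
\label{prop.forms}
The map $\eta\mapsto\omega_{\alpha_\eta}$ is a surjective homomorphism from $H^1(C,\Z/p\Z)$ to $\{P\,\Omega/G\mid P\in V\}$.
\end{prop}

\begin{proof}
We identify $H^1(C,\Z/p\Z)$ with $\Pic(C)[p]$.
Extend $\eta$ to a line bundle on the smooth model of $C$, and choose a rational section that generates it at the generic point $\zeta$ of $\overline C$.
The $p$th power of this section is a function $f$, which defines the cover and is a unit at $\zeta$.
Lift it to $\tilde f\in\cO^*_{\cS,\zeta}$, and let $g$ be a local equation at $\zeta$ of the model of $C$.

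For the appropriate sign, $\alpha_\eta\pm(\tilde f,g)_p$ is unramified along every curve whose closure contains $\zeta$.
We apply Lemma \ref{lem.unitsmodel} to this class at $\zeta$, and to $\alpha_\eta$ at the other points of codimension $1$ of $\PP^2_k$.
We find that $\omega_{\alpha_\eta}$ is regular off $\overline C$ and has at most a simple pole along $\overline C$, with residue $\pm\dlog\bar f$.

The map $\eta\mapsto\dlog\bar f$ is the composite
\[ \Pic(C)[p]\to\Pic(\overline C)[p]\to H^0(\overline C,\Omega^1). \]
The first map is surjective, since the $p$-torsion of the relative Jacobian is finite and flat over $\fo$.
The second is an isomorphism onto the forms fixed by the Cartier operator \cite[Prop.\ 10]{serre}.
\end{proof}

With Theorem \ref{thm.criterion}, this gives the following.
\begin{itemize}
\item[$(*)$] If $p$ is odd and the form $P\in V$ attached to $\eta$ defines a reduced curve with a component of positive geometric genus, then $X_\eta$ is not retract rational.
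\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm.smooth}]
If $\overline C$ is ordinary, then an $\F_p$-basis of $V$ is a $k$-basis of the space of ternary forms of degree $d-3$.
The discriminant is a nonzero polynomial of degree $3(d-4)^2$ on this space.
A nonzero polynomial of degree $N$ vanishes on a proportion at most $N/p$ of the points with coordinates in $\F_p$.
The remaining elements of $V$ define smooth curves of degree at least $3$.
So (i) follows from $(*)$.

For (ii) we allow $G$ to be an arbitrary ternary form of degree $d$.
Invariance of $P\,\Omega/G$ under the Cartier operator is expressed by the equations
\begin{equation}
\label{eqn.cartier}
(P_J)^p=(PG^{p-1})_{pJ+(p-1,p-1,p-1)},\qquad|J|=d-3,
\end{equation}
where a subscript denotes the coefficient of a monomial.
The right-hand sides are linear in $P$.
So \eqref{eqn.cartier} defines an $\F_p$-scheme $\Sigma$ of pairs $(G,P)$, which is finite and flat over the affine space of forms $G$.

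Let $\Sigma^\circ\subset\Sigma$ be the locus where $P$ satisfies the hypothesis of $(*)$.
It is open, since a rational curve specializes to a union of rational curves.
To see that it is nonempty, take homogeneous coordinates $x$, $y$, $z$, distinct lines $\ell_7,\dots,\ell_d$, and
\begin{gather*}
g=\tfrac14y^4-\tfrac12y^2z^2-x^2yz,\\
G=xzg\,\ell_7\cdots\ell_d,\qquad P=(y^3-yz^2-x^2z)\,\ell_7\cdots\ell_d.
\end{gather*}
On the chart $z=1$, where $\Omega=dx\wedge dy$, we have $P\,\Omega/G=\dlog x\wedge\dlog g$.
This is fixed by the Cartier operator.
The cubic factor of $P$ is smooth, since $p$ is odd.
So $(G,P)\in\Sigma^\circ$.

By flatness, the image of $\Sigma^\circ$ in the space of forms $G$ is open and nonempty.
We let $U$ be the corresponding open set of curves, and conclude by Proposition \ref{prop.forms} and $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.explicit}]
Let $G(x,y)$ be the right-hand side of the equation.
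The left-hand side is the norm form of the extension obtained by adjoining $\sqrt[3]x$.
So over $\C(x,y)$ the equation defines the usual open subset of the Brauer-Severi surface of $\alpha=(x,G)_3$.

Modulo $3$ we have
\[ \frac{\partial G}{\partial x}\equiv(y^2-1)^2,\qquad\frac{\partial G}{\partial y}\equiv x(y^3-y-x^2). \]
These vanish simultaneously only at $(0,\pm1)$, where $G=1$.
The points at infinity of the sextic satisfy $x^2+y^2=0$.
There, the derivative with respect to the homogenizing variable is $xy^4\ne0$.
So the sextic $C$ defined by $G$ is smooth modulo $3$, hence smooth.

The residues of $\alpha$ along $x=0$ and along the line at infinity are represented, up to inversion, by the cubes $y^6$ and $(1+y^2/x^2)^3$.
Thus $\alpha$ is unramified off $C$.
Finally,
\[ \omega_\alpha=\dlog x\wedge\dlog G=\frac{y^3-y-x^2}{G}\,dx\wedge dy. \]
In particular $\alpha\ne0$, so its discriminant is $C$.
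The form has a simple zero along the elliptic curve $y^3-y=x^2$, and Theorem \ref{thm.criterion} applies.
\end{proof}

\section{Application to symbols}
\label{sec.symbols}

It remains to prove Theorems \ref{thm.symbols} and \ref{thm.higher}.
By Lemma \ref{lem.unitsdivisor}, in both cases we may suppose that
\[ \xi=\sum_i\{a_i,b_i\},\qquad a_i,b_i\in\cO^*_{S,Z}. \]
Let $\dim(S)=2r$.
Choose \'etale coordinates $x,z_2,\dots,z_{2r}$ at the generic point of $Z$, with $x$ a local equation of $Z$.
Then
\begin{equation}
\label{eqn.top}
\dlog(\xi^r)=(\dlog\xi)^r=u\,x^j\,dx\wedge dz_2\wedge\dots\wedge dz_{2r},
\end{equation}
where $u\in\cO^*_{S,Z}$ and $j\ge1$.

We spread out these data over a finitely generated subring $B\subset\C$.
After localizing $B$, we have a smooth projective $B$-scheme with an open subscheme on which:
\begin{itemize}
\item the coordinates are \'etale;
\item $a_i$, $b_i$, and $u$ are units;
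\item the divisor $x=0$ has nonempty irreducible geometric fibers, which for $r=1$ have the same geometric genus as $Z$.
\end{itemize}
For every sufficiently large $p$ there is a $p$-adic place with $B\subset\fo$.
Base change then gives a model $\cS$.
At any $k$-point $s$ of the divisor $x=0$ we obtain coordinates, by subtracting constants from the $z_i$.

\begin{proof}[Proof of Theorem \ref{thm.symbols}]
Let $p$ be a prime factor of $n$, and put $e=v(n)$.

For (i), we take $p$ large and odd, with $\cS$ and $s$ as above.
We apply Theorem \ref{thm.max} to $\beta=\xi$, with $c=1$ and $h=ux^j$.
Condition (a) holds since the reduction of $Z$ has positive genus, and (b) is \eqref{eqn.MS}.
Since $(e+\delta)/2<e$, Proposition \ref{prop.tube} supplies weights satisfying (c) and (d).

For (ii), in view of (i), it suffices to fix $p$ and to show that $X_n(\xi)$ is not retract rational once $e$ is large.
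Choose a $p$-adic place at which $Z$ is not a Mumford curve.
Over a suitable finitely generated field $K$, with uniformizer $\pi$, the curve $Z$ has a model whose special fiber has a generically smooth, geometrically irreducible component of positive geometric genus.
Let $A$ be the local ring at the generic point of this component.
It is a discrete valuation ring with uniformizer $\pi$, and its residue field is separable over that of $K$.

Choose a projective model $\cS$ of $S$ over $\fo_K$, such that the local ring at the image $\zeta$ of the closed point of $\Spec(A)$ surjects onto $A$.
For this it is enough to include lifts to $\cO_{S,Z}$ of generators of $A$ among the affine coordinates.
By N\'eron's desingularization \cite[Ch.\ 3]{BLR}, after blow-ups in the special fiber we may suppose that $\cS$ is smooth at $\zeta$.
The map $\cO_{\cS,\zeta}\to A$ remains surjective.
We take for $x$ a generator of its kernel, and for $z_2$ a lift of a separating element of the residue field of $A$.
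Let $u$ be defined by \eqref{eqn.top} for this choice.

Each of $a_i$, $b_i$, $u$ is a quotient of elements of the form $\pi^lf+xf'$, with $f\in\cO^*_{\cS,\zeta}$ and $f'\in\cO_{\cS,\zeta}$.
Blowing up the closure of $\zeta$ preserves the above properties and replaces $x$ by $x/\pi$.
So after finitely many such blow-ups, each of $a_i$, $b_i$, $u$ is a constant times a unit at $\zeta$.
We discard the constants in $a_i$ and $b_i$, pass to $\fo$, and take a general $k$-point $s$ of the closure of $\zeta$.
Then
\[ \dlog\xi=c\,h\,dx\wedge dz_2, \]
where $c\in\C^*$ and $h$ is $x^j$ times a unit at $s$.
None of these choices depends on $n$.
By Proposition \ref{prop.tube}, Theorem \ref{thm.max} applies as soon as $e>2v(c)+\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.higher}]
We take for $B$ a localization of the ring of integers of the number field.
Let $p>3r$ be large, and extend the given prime to a $p$-adic place with $k$ uncountable.
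The reduction of $Z$ is not uniruled, so it has a $k$-point $s$, in the open set chosen above, that lies on none of its rational curves.
By Hensel's lemma, $s$ lifts to a section $\sigma$ with $x(\sigma)=0$.
We use the coordinates of Proposition \ref{prop.degenerate}.

We apply Theorem \ref{thm.max} to $\beta=\xi^r$, with $c=1$ and $e=rv(n)$.
By \eqref{eqn.top}, $h$ is $x^j$ times a unit, so (a) holds.
Condition (b) follows from \eqref{eqn.MS}, and (c) from Proposition \ref{prop.degenerate}.
The sum of the weights is $(r-\frac13)\mu$.
Since $\delta<1/(3r-1)$ and $v(n)\ge1$, we have
\[ \big(r-\tfrac13\big)(v(n)+\delta)<rv(n). \]
So (d) holds for $\mu$ close to $v(n)+\delta$.
\end{proof}

\begin{exam}
Let $S=\PP^{2r}$, with affine coordinates $x_1,y_1,\dots,x_r,y_r$, let $g$ be a polynomial over a number field, and put
\[ \xi=\{x_1,g\}+\{x_2,y_2\}+\dots+\{x_r,y_r\}. \]
Off the coordinate hyperplanes and $g=0$, the zero divisor of $(\dlog\xi)^r$ is defined by $\partial g/\partial y_1$, which may be prescribed.
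If it is birational to an abelian variety, then the hypothesis of Theorem \ref{thm.higher} holds for all large $p$.
\end{exam}

\begin{rema}
For $p$ large, the proof of Theorem \ref{thm.symbols}(i) gives more.
If $p^e$ divides $n$, then the degree of every unirational parametrization of $X_n(\xi)$ is divisible by $p^{\lceil e/2\rceil}$.
Indeed, $\varepsilon$ may be taken arbitrarily close to $(e-\delta)/2$.
\end{rema}

\end{document}
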